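\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\bd}{\partial}
\newcommand{\x}{\times}
\newcommand{\e}{\epsilon}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[K-contact non-Sasakian $5$-manifolds for every $b_2$]{K-contact simply connected $5$-manifolds with no Sasakian structure, for every second Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

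\begin{document}

\begin{abstract}
We construct a simply connected rational homology $5$-sphere which is K-contact but not Sasakian. More generally, we obtain simply connected K-contact non-Sasakian $5$-manifolds with any second Betti number, both spin and non-spin when $b_2\geq1$. The examples known so far were spin with $b_2=2$. The proof has two parts: (a) a gluing construction of symplectic $4$-orbifolds, one of them with $b_2=1$ and with canonical class represented by a symplectic torus; (b) obstructions to the existence of algebraic surfaces with cyclic singularities containing curves of the corresponding genera.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Sasakian and K-contact manifolds play in odd dimensions the roles that K\"ahler and symplectic manifolds play in even dimensions, and one wants to know how far apart the two classes are topologically. A \emph{K-contact structure} on a compact manifold $M$ is a contact form together with a compatible metric for which the Reeb field is Killing. It is \emph{Sasakian} if the metric cone over $M$ is K\"ahler. A manifold with either structure also has a \emph{quasi-regular} one \cite{BG,Ruk}. It is then a Seifert circle bundle over a cyclic orbifold, which is symplectic or K\"ahler respectively. The structure is \emph{semi-regular} if the space underlying this orbifold is a manifold.

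Simply connected K-contact manifolds with no Sasakian structure were found in dimensions $\geq 9$ in \cite{HT}, and in dimension $7$ in \cite{MT}. Simply connected compact $5$-manifolds, called \emph{Smale--Barden manifolds}, are classified by $H_2(M,\ZZ)$ and $w_2(M)$ \cite{Barden,Smale}. Boyer and Galicki asked whether one of them is K-contact but not Sasakian \cite[Open Problem 10.2.1]{BG}. Building on work of Koll\'ar \cite{Kollar} and of Mu\~noz, Rojo and Tralle \cite{MRT}, Ca\~nas, Mu\~noz, Rojo and Viruel settled the semi-regular version.

\begin{theorem}[\cite{CMRV}]\label{thm:CMRV}
Some Smale--Barden manifold with $b_2=11$ has a semi-regular K-contact structure and no semi-regular Sasakian structure.
\end{theorem}

The problem itself was then solved by Mu\~noz, with a K-contact structure that is not semi-regular.

\begin{theorem}[\cite{Mu2}]\label{thm:Mu}
Some spin Smale--Barden manifold with $b_2=2$ is K-contact and not Sasakian.
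\end{theorem}

Mu\~noz and Rojo \cite{MR} have recently enlarged this family and made it effective. Their manifolds are again spin with $b_2=2$, and their explicit bounds require torsion at more than $2^{2^{20000}}$ primes. The method rests on a symplectic orbifold with $b_2^+=3$, so it cannot reach $b_2(M)\leq 1$. Our main result removes the restrictions on $b_2$ and $w_2$.

\begin{theorem}\label{thm:main}
For every $k\geq0$ there are infinitely many spin Smale--Barden manifolds with $b_2=k$ which admit a K-contact structure and no Sasakian structure. For every $k\geq1$ there are also infinitely many non-spin ones. For $k=9$ there are examples whose K-contact structure is semi-regular.
\end{theorem}

A contact Smale--Barden manifold with $b_2=0$ is spin, since $w_2$ lifts to $H^2(M,\ZZ)=0$. So the theorem covers every possible combination of second Betti number and spin type. Its last sentence strengthens Theorem \ref{thm:CMRV} by excluding all Sasakian structures. We do not determine which torsion groups can occur.

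The manifolds are described by their homology. Fix $g\geq 1$ and a finite non-empty set $\cD$ of positive integers. Take distinct primes $p_0$ and $p_d$, $d\in\cD$, all larger than $19$, with $p_d\nmid d$. Put
\begin{align*}
\sA_0&=(\ZZ/p_0)^2\oplus\bigoplus_{d\in\cD}(\ZZ/p_d)^{171d^2+9d+2},\\
\sA_1&=\ZZ\oplus\bigoplus_{d\in\cD}\Big((\ZZ/p_d)^{d^2+(6g-3)d+2}\oplus(\ZZ/p_d^2)^{2g}\Big),\\
\sA_k&=\ZZ^k\oplus\bigoplus_{d\in\cD}\Big((\ZZ/p_d)^{2d^2+2}\oplus\bigoplus_{i=2}^{k+1}(\ZZ/p_d^i)^{2}\Big),\qquad k\geq2,\\
\sA_9'&=\ZZ^9\oplus\bigoplus_{d\in\cD}\Big((\ZZ/p_d)^{d^2+3d+2}\oplus\bigoplus_{i=2}^{10}(\ZZ/p_d^i)^{2}\Big).
\end{align*}

\begin{theorem}\label{thm:exist}
Each of these groups is the second homology of a K-contact Smale--Barden manifold, semi-regular in the case of $\sA_9'$. For every $k\geq0$, the group $\sA_k$ is realized by a spin one. The groups $\sA_1$ and $\sA_k\oplus(\ZZ/2)^2$, $k\geq2$, are realized by non-spin ones.
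\end{theorem}

\begin{theorem}\label{thm:non}
No Sasakian Smale--Barden manifold has second homology
\begin{enumerate}
\item[(a)] $\sA_0$, if $\cD$ contains $1,\dots,10$ and nine primes larger than $10^9$;
\item[(b)] $\sA_1$, if $\cD$ contains $35$ odd primes $d$ such that $d^{12}\leq 6g-3$ and $(d+6g-3)/2$ is prime (such $g$ and $\cD$ exist);
\item[(c)] $\sA_k$ or $\sA_k\oplus(\ZZ/2)^2$ with $k\geq2$, or $\sA'_9$ with $k=9$, if $\cD$ contains $1,\dots,8k+13$ and $8k+13$ primes larger than a constant depending only on $k$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows by varying the primes. In particular, torsion at twenty primes is enough for a rational homology sphere.

The central case is $k=0$. We glue a piece of a rational elliptic surface to the product of a circle and the trefoil exterior. The result contains a chain of symplectic spheres of squares $-3,-2,\dots,-2$, and a symplectic torus meeting it once. Contracting the chain gives an orbifold with $b_2=1$ in which the torus is canonical. The torsion of $\sA_0$ remembers enough of this to force $p_g>0$ on an algebraic surface with $b_2=1$, which is absurd.

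Several ideas come from earlier work. Using so many isotropy curves that most of them miss the singular points is due to Koll\'ar \cite{Kollar}, and was extended to families of disjoint curves in \cite{Mu2}. The use of adjoint linear systems follows \cite{MRT,CMRV}. Our $(-3)$-sphere is modelled on the double node construction of Fintushel and Stern \cite{FS2}, who cap a twice punctured disc in a knot exterior with two vanishing discs. Our orbifold for $k=2$ is a variant of the one in \cite{Mu2}.

Section \ref{sec:2} contains the symplectic tools and Section \ref{sec:3} the orbifolds. Theorem \ref{thm:exist} is proved in Section \ref{sec:4}, except for the claims about $w_2$, which are left to Section \ref{sec:6}. Theorem \ref{thm:non} is proved in Section \ref{sec:5}.

\section{Symplectic gluing}\label{sec:2}

\subsection{Gluing along the boundary}

Let $N$ be a closed oriented $3$-manifold. A triple $(\beta,\alpha,\ell)$, formed by a closed $2$-form, a closed $1$-form and an oriented link, is \emph{admissible} if $\alpha\wedge\beta>0$ and $\alpha|_\ell>0$. Two such triples are \emph{equivalent} if they are joined by a smooth path of admissible triples with $[\beta]$ constant. The following is a relative form of Thurston's trick.

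\begin{lemma}\label{lem:glue}
Let $(W,\omega)$, $(W',\omega')$ be compact symplectic $4$-manifolds with $\bd W=N=-\bd W'$. Let $P\subset W$, $P'\subset W'$ be properly embedded symplectic surfaces. Suppose that $(\beta_t,\alpha_t,\ell_t)$ is an equivalence with $(\beta_0,\ell_0)=(\omega|_N,\bd P)$ and $(\beta_1,\ell_1)=(\omega'|_N,-\bd P')$. Then $W\cup([0,1]\x N)\cup W'$ has a symplectic form extending $\omega$ and $\omega'$, for which the union of $P$, $P'$ and the trace of $\ell_t$ is symplectic. Away from $t=0,1$, where the path may have to be adjusted, this form restricts to $\beta_t$ on $\{t\}\x N$.
\end{lemma}

\begin{proof}
Extend $\omega,P$ and $\omega',P'$ slightly into the neck. Admissibility is an open condition, so we may assume that near $t=0,1$ the pairs $(\beta_t,\ell_t)$ are the slices of these extensions. The closed $2$-forms on the neck with slices $\beta_t$ are the forms $\eta=\beta_t+dt\wedge\zeta_t$ with $d\zeta_t=\dot\beta_t$. Such $\zeta_t$ exist because $[\beta_t]$ is constant. Using a partition of unity in $t$, we make $\eta$ agree with the extensions near the ends.

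Let $\chi(t)\geq0$ vanish near $t=0,1$ and be positive on the closure of the region where $\eta$ differs from the extensions. The form $\eta+\lambda\chi\,dt\wedge\alpha_t$ is closed, and its square is $\eta^2+2\lambda\chi\,dt\wedge\alpha_t\wedge\beta_t$. For a large constant $\lambda$, it is symplectic and positive on the trace of $\ell_t$.
\end{proof}

\subsection{Configurations}

Let $X$ be a closed symplectic $4$-orbifold with isolated cyclic singularities, and $X^\circ$ its smooth part.

\begin{definition}
A \emph{configuration} in $X$ is a finite family of closed connected symplectic surfaces which meet transversely and positively, with no triple points, and such that each singular point lies on exactly one of them, as a coordinate axis of the chart $\CC^2/\ZZ_n$.
\end{definition}

Singular points will come from chains of symplectic spheres of squares $-b_1,\dots,-b_l\leq-2$. Such a chain has a toric neighbourhood \cite{Sy}. Prolonging the two unbounded edges of the moment polygon until they meet contracts the chain to a cyclic point of order $n$, where $n/q=[b_1,\dots,b_l]$; see also \cite[Proposition 11]{Mu2}. Suppose that a symplectic surface meets the chain once, positively and transversely, in its first sphere. After a local isotopy \cite[Lemma 2.3]{Gompf} it lies over an unbounded edge. So it becomes a coordinate axis at the singular point, and its square increases by $q/n$.

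\subsection{Multiples of a surface}

For smooth surfaces, compare the next lemma with the construction of multiples in \cite{MR}. We will need the explicit model.

\begin{lemma}\label{lem:mult}
Let $\Sigma$ be a member of a configuration, with $\Sigma^2>0$, containing at most one singular point, of order $n$ (put $n=1$ if there is none). For any positive multiple $e$ of $n$, we can add to the configuration a surface $D\subset X^\circ$, arbitrarily close to $\Sigma$, with
\begin{equation}\label{eqn:genus}
2g(D)-2=e\big(2g(\Sigma)-1-\tfrac1n\big)+e(e-1)\Sigma^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose a complex structure on $\Sigma$ and a holomorphic structure on its symplectic normal orbibundle $\nu$. On a small tubular neighbourhood $U\subset\nu$, the symplectic form tames the resulting complex structure. The power $\nu^{\otimes e}$ is an ordinary line bundle of degree $e\Sigma^2>0$. Take a smooth section $f$ of it with exactly $e\Sigma^2$ zeros, away from the singular point and the other surfaces, which equals a holomorphic coordinate $u$ near each zero. For small $\e>0$ put
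\[
D=\{w\in\nu : w^{\otimes e}=\e f\}.
\]
Near a zero of $f$ this is the smooth complex curve $w^e=\e u$, transverse to $\Sigma$. Elsewhere, in each chart, it consists of $e$ disjoint nowhere vanishing sections, which are $C^1$-small. So $D$ is symplectic, lies in $X^\circ$, and meets the other surfaces as required. The projection $D\to\Sigma$ has degree $e$. It is totally ramified over the zeros of $f$ and has $e/n$ points over the singular point. Hence $D$ is connected, and \eqref{eqn:genus} is the Riemann--Hurwitz formula.
\end{proof}

\section{Configurations of symplectic surfaces in $4$-orbifolds}\label{sec:3}

\subsection{Blocks}

On $T^3=\RR^3/\ZZ^3$, oriented by the coordinates $(x_0,x_1,x_2)$, consider the \emph{standard triple}
\[
\beta=dx_1\wedge dx_2+dx_2\wedge dx_0+dx_0\wedge dx_1,\qquad \alpha=dx_0+dx_1+dx_2,
\]
and $\ell=\ell_0\cup\ell_1\cup\ell_2$, where the $\ell_i$ are disjoint straight circles directed by $\bd/\bd x_i$. Note that $\beta$ is the contraction of the volume form with $[\ell_0]+[\ell_1]+[\ell_2]$. Two circles $\ell_i,\ell_j$ are disjoint exactly when the third coordinate takes different values on them. So the space of possible positions of $\ell$ is $\{(u,v)\in T^2:u\neq v\}^3$. This is connected, hence all standard triples are equivalent.

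A \emph{block} is a compact symplectic $4$-manifold with a properly embedded symplectic surface, whose boundary data are equivalent to the standard triple under an oriented identification of the boundary with $T^3$. Each component of the surface has a \emph{relative square}, computed by framing the $\ell_i$ with constant vector fields.

\begin{lemma}\label{lem:blocks}
Two blocks can be glued symplectically, together with their surfaces, matching the circles by any cyclic permutation. Squares are obtained by adding relative squares. The neck contains any number of disjoint symplectic tori of square zero, each meeting the glued surface in just one point, positively, in a prescribed one of its three annuli.
\end{lemma}

\begin{proof}
A cyclic permutation of coordinates followed by $x\mapsto-x$ preserves $\beta$ and reverses $\alpha$, the circles and the orientation. Apply Lemma \ref{lem:glue} with a path which rests for some time at the standard triple. The tori are $\{t\}\x\{x_i=c\}$, with $c$ generic and a different $t$ for each torus.
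\end{proof}

\subsection{The elliptic block}

Let $R\to\PP^1$ be the rational elliptic surface given by the pencil
\[
y^2=x^3-3x+t .
\]
Its nine base points are infinitely near the flex at infinity. The exceptional curves form a chain $\sigma,C_1,\dots,C_8$, where $\sigma$ is a section, $\sigma^2=-1$ and $C_j^2=-2$. The proper transform $C_9$ of the line at infinity meets the chain once, in $C_6$. The curves $C_1,\dots,C_9$ make up the fibre at $t=\infty$, and the fibres at $t=\pm2$ are nodal.

Let $W=\{|t|\geq\e\}\subset R$, for small $\e>0$. It is simply connected, since the meridian of the deleted fibre bounds the disc $\Delta_0=\sigma\cap W$, and $\chi(W)=12$. On $\RR\x\RR$, the function $t=y^2-x^3+3x$ has a local minimum at $(-1,0)$. Let $\Delta_1$ be the component of $\{t\leq-\e\}$ containing it. Likewise let $\Delta_2\subset\RR\x i\RR$ be the component of $\{t\geq\e\}$ containing the local maximum $(1,0)$. These are the vanishing discs of the two nodal fibres. The three discs are disjoint, and $\Delta_1,\Delta_2$ miss the $C_j$.

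\begin{proposition}\label{prop:W}
For a symplectic form taming the complex structure, $(W,\Delta_0\cup\Delta_1\cup\Delta_2)$ is a block. Each disc has relative square $-1$.
\end{proposition}

\begin{proof}
Take a K\"ahler form $\omega_R$ on $R$ giving area $1$ to the fibres. By averaging, we may assume that it changes sign under both involutions $(x,y)\mapsto(\bar x,\pm\bar y)$. Then it vanishes on $\Delta_1$ and $\Delta_2$.

The form $\Omega=dx\wedge dy/t$ is holomorphic on $W$. Along the fibre $F_0$ at $t=0$, its polar part is $-\frac{dt}{t}\wedge dz$, with $dz=dx/2y$. The periods of $dz$ form a square lattice $\varpi(\ZZ+i\ZZ)$, $\varpi>0$. Put
\[
\omega=\omega_R+\re(c\,\Omega),\qquad c=\frac{1-i}{2\pi\varpi}.
\]
This form is closed, and it tames the complex structure because $\Omega$ vanishes on complex lines. The restriction of $\Omega$ to $\Delta_1$ is real, its restriction to $\Delta_2$ is imaginary, and both vanish nowhere. So the three discs are symplectic.

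Trivialize the fibration smoothly near $F_0$. Write $t=e^{-r-2\pi ix_0}$ and $z=\varpi(x_1+ix_2)$, with $\sigma=\{z=0\}$. Then $r$ increases outwards, $(x_0,x_1,x_2)$ orients $\bd W$, and the leading term of $\re(c\,\Omega)$ is
\[
\tfrac{1}{2\pi}\,dr\wedge(dx_1+dx_2)+dx_2\wedge dx_0+dx_0\wedge dx_1 .
\]
Hence, as $\e\to0$, the form $\omega|_{\bd W}$ converges within its cohomology class to
\[
h\,dx_1\wedge dx_2+dx_2\wedge dx_0+dx_0\wedge dx_1,
\]
where $h(x_1,x_2)>0$ has mean $1$. The boundaries of the discs converge to
\[
\{x_1=x_2=0\},\qquad \{x_0=x_2=\tfrac12\},\qquad \{x_0=0,\ x_1=\tfrac12\}.
\]
Here the last two are the ovals of $F_0$ over $[-\sqrt3,0]$ and $[0,\sqrt3]$. By the formula for the leading term, $\bd\Delta_i$ is directed by $+\bd/\bd x_i$. The limit is admissible for the standard $\alpha$, and stays so as we deform $h$ linearly to $1$. Thus we have a block.

The constant framing of $\bd\Delta_0$ extends over $\sigma-\Delta_0$, so $\Delta_0$ has relative square $\sigma^2=-1$. For $j=1,2$, multiplication by $i$ identifies $T\Delta_j$ with the normal bundle, reversing orientation. It sends the tangent field of $\bd\Delta_j$ to a field that is constant in the limit. So the relative square is $-\chi(\Delta_j)=-1$.
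\end{proof}

\subsection{The trefoil block}

Let $\cQ$ be the space of unordered triples of distinct points of $\CC$, modulo translations and positive dilations. It is the complement of the trefoil knot, and $\pi_1(\cQ)$ is the braid group on three strands. Rotations act locally freely on $\cQ$. The quotient is a complex orbifold $O$, a plane with two cone points.

A triple with two very close points is a translate of $\{b,\pm\sqrt a\}$ with $\tau=a/b^2$ small, and $\tau$ is a holomorphic coordinate at the puncture of $O$. On the end of $\cQ$ we have coordinates $|\tau|$, $\theta_1=\arg a$ and $\theta_2=\arg b$. Let
\[
V=(\cQ-\{|\tau|<\e\})\x S^1 ,
\]
with angle $s$ on the last factor. Then $\chi(V)=0$. Also $\pi_1(V)$ is normally generated by loops in $\bd V$, because the $\theta_1$-circle is a half twist.

\begin{proposition}\label{prop:V}
There are a symplectic form on $V$ and an embedded pair of pants $P\subset V$ such that $(V,P)$ is a block. The relative square of $P$ is $0$.
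\end{proposition}

\begin{proof}
Define $j:\CC-\{\pm1\}\to\cQ\x S^1$ by
\[
j(u)=\Big(\text{roots of } z(z^2-2uz+1),\ \arg(u-1)\Big).
\]
The roots are $0,w,1/w$, where $2u=w+1/w$. Their ratio $w^2$ is a local coordinate both in the $u$-plane and in an orbifold chart of $O$. So $j$ is an immersion, transverse to the torus fibres of $\cQ\x S^1\to O$, and its projection to $O$ is holomorphic.

Let us see that $j$ is injective. Take a triple $\{e_1,e_2,e_3\}$ with monic polynomial $\psi$. The values of $u$ which produce it correspond to the roots with $\psi'(e_i)>0$. Suppose that $e_1,e_2$ are two such roots. As $\psi'(e_1)/\psi'(e_2)=-(e_1-e_3)/(e_2-e_3)$, the point $e_3$ lies on the segment between them. As $\psi'(e_1)>0$, this segment is horizontal. Thus one of the two values of $u$ lies in $(1,\infty)$ and the other in $(-\infty,-1)$. They have $s=0$ and $s=\pi$ respectively, so their images differ.

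As $u\to\pm1$ we have $a=u^2-1$ and $b=-u$. As $u\to\infty$, with $w\to0$, we have $a=w^2/4$ and $b=1/w-w/2$. So for small $\e$ the image of $j$ meets $V$ in a pair of pants $P$. In the coordinates $(\theta_1,\theta_2,s)$, its boundary circles around $u=1,-1,\infty$ converge as $\e\to0$ to
\begin{equation}\label{eqn:circles}
(\vartheta,\pi,\vartheta),\qquad(\vartheta,0,\pi),\qquad(2\vartheta,-\vartheta,-\vartheta),
\end{equation}
oriented by decreasing $\vartheta$. These straight circles are disjoint. Their classes form a basis of $H_1(\bd V,\ZZ)$, with sum $(-4,1,0)$.

Let $\phi:\cQ\to S^1$ be the argument of the discriminant, and $\omega_O$ the pull-back of an orbifold area form on $O$. Since $d\phi$ does not vanish on the rotation orbits, the form
\[
\omega=d\phi\wedge ds+\lambda\,\omega_O
\]
is symplectic for $\lambda>0$. For large $\lambda$ it is positive on $P$. Its restriction to $\bd V$ is $d\phi\wedge ds$, and the boundary data are admissible for $\alpha=-d\arg\tau=2d\theta_2-d\theta_1$.

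The discriminant of $\{b,\pm\sqrt a\}$ is $4ab^4(1-\tau)^2$. So $\omega|_{\bd V}$ converges, within its cohomology class, to $(d\theta_1+4d\theta_2)\wedge ds$. The limit is still admissible, and $\alpha$ takes the values $1,1,4$ on the directions of the circles \eqref{eqn:circles}. The kernel of the limit form is spanned by the sum $(-4,1,0)$. Now take the three classes, ordered positively, as coordinate axes. The limit form is a multiple of the standard $\beta$, and a positive one by admissibility. Rescale $\omega$ and deform $\alpha$ linearly to the standard $1$-form. This shows that $(V,P)$ is a block.

Finally, $\bd/\bd s$ is constant and nowhere tangent to $P$, so the relative square is $0$.
\end{proof}

\subsection{An orbifold with $b_2=1$}\label{subsec:X0}

Glue $W$ to $V$ by Lemma \ref{lem:blocks}. We get a simply connected symplectic manifold with $\chi=12$, hence $b_2=10$. The surface $S_0=P\cup\Delta_0\cup\Delta_1\cup\Delta_2$ is a symplectic sphere of square $-3$, and $S_0,C_1,\dots,C_8$ is a chain with
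\[
[3,2,\dots,2]=19/9 .
\]
Take a torus $T_0$ in the neck meeting $S_0$ once, and contract the chain. This gives an orbifold $X_0$ with $b_2=1$ and one singular point, of order $19$. It carries the configuration $\{T_0\}$, with $T_0^2=9/19$.

\begin{remark}
By adjunction $K_{X_0}\cdot T_0=9/19$, so $T_0$ represents the canonical class. The tree $S_0\cup C_1\cup\dots\cup C_9$ appears in \cite[Section 3]{MaT}, as a cap for a hypothetical acyclic Stein filling of the Brieskorn sphere $\Sigma(2,3,13)$.
\end{remark}

\subsection{Orbifolds with $b_2\geq3$}\label{subsec:Xk}

Let $k\geq2$. Glue $W$ to a second copy $W'$, matching $\Delta_i$ with $\Delta'_{i-1}$ (indices modulo $3$). The result $Z$ is simply connected, with $b_2=22$. It contains the spheres $S_i=\Delta_i\cup\Delta'_{i-1}$, and three disjoint chains of $(-2)$-spheres
\[
S_0,C_1,\dots,C_8;\qquad S_1,C_1',\dots,C_8';\qquad S_2 .
\]
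Take disjoint tori $T_0,\dots,T_k$ in the neck, with $T_i$ meeting $S_i$ for $i\leq2$, and $T_j$ meeting $S_0$ for $j\geq3$. The projections of $T_0,T_1,T_2$ to the orthogonal complement of the chains are mutually orthogonal and have positive squares. So these three tori and the $19$ spheres span $H_2(Z,\QQ)$, and adjunction gives $c_1(Z)=0$.

For each $j\geq3$, blow up the point $T_j\cap S_0$, and then the point where the exceptional sphere meets $S_0$. This creates a $(-2)$-sphere $B_j$ meeting $T_j$, and a $(-1)$-sphere $B'_j$ joining $B_j$ to $S_0$. Contract the three chains and the $B_j$. We obtain an orbifold $X_k$ with
\[
b_2=22+2(k-2)-19-(k-2)=k+1 .
\]
It carries the configuration of disjoint tori $\{T_0,\dots,T_k\}$. The torus $T_2$ contains one singular point, of order $2$, and $T_2^2=1/2$.

\subsection{Two configurations from knot surgery}\label{subsec:knot}

Let $R_*$ be either $R$ or the blow-up of $\PP^2$ at the base points of a general pencil of cubics. Mark the exceptional sections (one or nine of them) and a general line. Remove a neighbourhood $D^2\x F$ of a general fibre, trivialized so that the marked curves are horizontal. Fix a vanishing cycle $v\subset F$ whose vanishing disc misses the line and all the exceptional curves. One gets it by parallel transport along a general path, using a connection tangent to the marked curves.

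Let $Q$ be the exterior of a fibred knot of genus $g$, with fibre $\Phi$. Choose a monodromy which preserves area and is the identity near $\bd\Phi$. Then $Q\x S^1$ is a symplectic $\Phi$-bundle over $T^2$. Identify $F$ with $T^2$, preserving orientation and total area, so that $v$ becomes a meridian of the knot in a generic copy $Q\x\{s_0\}$. Lemma \ref{lem:glue} applies, with $\alpha$ the angular form on $\bd\Phi$. It glues $Q\x S^1$ in place of $D^2\x F$, and caps each puncture of the marked curves with a copy of $\Phi$. This is the knot surgery of \cite{FS1}. The result is simply connected with $b_2=10$. Each section becomes a symplectic surface of genus $g$. The line becomes a symplectic surface $L$, disjoint from them, with
\[
g(L)=3g,\qquad L^2=1 .
\]

For $R_*=R$, contract $C_1,\dots,C_8$. We get an orbifold $X_1$ with $b_2=2$ and one singular point, of order $9$. Its configuration is $\{L,E\}$, where $E$ comes from $\sigma$. For the general pencil and $g=1$, we get a manifold $X'_9$ with $b_2=10$. Its configuration consists of $L$ and nine disjoint tori.

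\section{Fundamental group of the K-contact $5$-manifolds}\label{sec:4}

A \emph{weighting} of a configuration $\{D_i\}$ in $X$ is a choice of integers $m_i\geq1$, coprime for intersecting surfaces. After making the intersections orthogonal \cite[Lemma 6]{MRT}, it defines a cyclic symplectic orbifold $\cX$ with isotropy $m_i$ along $D_i$ \cite[Propositions 22 and 23]{Mu1}. The group $\pi_1^{\orb}(\cX)$ is the quotient of
\[
\Pi=\pi_1\big(X-\textstyle\bigcup D_i\big)
\]
by the relations $\mu_{D_i}^{m_i}=1$, where $\mu_D$ denotes a meridian of $D$.

\begin{proposition}\label{prop:pi1}
For each configuration of Section \ref{sec:3}, and any weights prime to $3$, we have $\pi_1^{\orb}(\cX)=1$.
\end{proposition}

\begin{proof}
We compute $\Pi$ in the simply connected manifold before the contraction, deleting the chains and the surfaces of the configuration. It is normally generated by their meridians. We use Mumford's relation \cite{Mum}: if a sphere $C$ of square $-b$ meets the other deleted surfaces in at most two points, with meridians $\mu',\mu''$, then $\mu_C^b=\mu'\mu''$. Here absent meridians are read as $1$, and so is $\mu_C$ if $C$ is not deleted.

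Consider $X_0$ or $X_k$, $k\geq2$, and put $\xi=\mu_{C_8}$. Then $\mu_{C_j}=\xi^{9-j}$ for $j\leq 8$, and $\mu_{S_0}=\xi^9$. The sphere $C_9$ gives $\xi^3=1$. Hence $\mu_{S_0}=1$, and the relation for $S_0$ gives $\mu_{T_0}=\xi^{-8}=\xi$. As the weight of $T_0$ is prime to $3$, all these meridians die in $\pi_1^{\orb}(\cX)$. This settles $X_0$.

For $X_k$, the same argument in $W'$ shows that $\mu_{S_1}=1$ in $\Pi$, and that the meridians of $T_1$ and the $C'_j$ die. For $j\geq3$, the spheres $B'_j$ and $B_j$ give $\mu_{B_j}=\mu_{T_j}=1$. Next, take a generic torus $\{x_2=c\}$ in a standard slice of the neck lying between $W$ and all the $T_j$. It shows that $\mu_{S_2}$ is the commutator of two loops in the directions $x_0$ and $x_1$. The second loop can be translated in $T^3-\ell$ until it is a close parallel of $\ell_1$. Since $\Delta_1$ meets no other deleted surface, this loop is conjugate to a power of $\mu_{S_1}=1$. So $\mu_{S_2}=1$ and $\mu_{T_2}=\mu_{S_2}^2=1$.

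For $X_1$ and $X_9'$, the vanishing disc kills the meridian of the knot, and so the whole group of $Q\x\{s_0\}$. In particular it kills $\pi_1(\Phi)$ and the loop $\bd\Phi$, which is the meridian of $F$. The complement in $R_*$ of the line and the exceptional curves is $\CC^2$ minus finitely many points, which is simply connected. Hence the group of the $R_*$ side is normally generated by the meridian of $F$. The group of the other side is generated by $\pi_1(\Phi)$ and loops in the common boundary. So $\Pi=1$.
\end{proof}

Next we move prime factors of a weight onto new surfaces.

\begin{lemma}\label{lem:split}
In Lemma \ref{lem:mult}, suppose that the configuration is weighted, that $\pi_1^{\orb}=1$, and that $\Sigma$ has weight $mp$, where $p$ is a prime not dividing $me$. Give $\Sigma$ the new weight $m$, and $D$ the weight $p$. Then $\pi_1^{\orb}$ is still trivial.
\end{lemma}

\begin{proof}
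The old complement retracts onto its part outside $U$, which lies in the new complement. This gives a homomorphism from the old $\Pi$ to the new orbifold group. Let $\gamma$ be the image of the old meridian of $\Sigma$.

Over a small disc around a zero of $f$, the complement of $\Sigma\cup D$ in $U$ is a bidisc minus $\{w(w^e-\e u)=0\}$. By weighted homogeneity it is homotopy equivalent to the complement of this curve in $\CC^2$, which is $\CC^*\x\CC^*$. Hence $\gamma=\mu_\Sigma\mu_D^e$, with commuting factors. So $\gamma^{mp}=1$, and the homomorphism factors through the old orbifold group, which is trivial.

Thus $\gamma$ and the meridians of all other surfaces vanish. The elements $\mu_\Sigma$ and $\mu_D^e$ are inverse to each other and have coprime orders, so $\mu_\Sigma=\mu_D=1$. The new group is therefore $\pi_1(X^\circ)$, which is a quotient of the old one.
\end{proof}

We recall the homology of a Seifert bundle, due to Koll\'ar \cite{Kollar}, in the form given in \cite[Theorem 36]{Mu1}.

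\begin{theorem}\label{thm:homology}
Let $M\to X$ be a $5$-dimensional Seifert bundle with $H_1(M,\ZZ)=0$, whose isotropy surfaces $D_i$ have multiplicities $m_i$ and genera $g_i$. Then $H^2(X,\ZZ)\to\bigoplus H^2(D_i,\ZZ/m_i)$ is onto, and
\begin{equation}\label{eqn:H2}
H_2(M,\ZZ)=\ZZ^{b_2(X)-1}\oplus\bigoplus_i(\ZZ/m_i)^{2g_i}.
\end{equation}
\end{theorem}

If $\pi_1^{\orb}(\cX)=1$, the group $\Lambda=H^2_{\orb}(\cX,\ZZ)$ of line orbibundles is free of rank $b_2(X)$.

\begin{proposition}\label{prop:seifert}
If $\pi_1^{\orb}(\cX)=1$, then for some $c\in\Lambda$ the circle bundle $M$ of $c$ is a simply connected K-contact manifold, with homology \eqref{eqn:H2}. If $b_2(X)\geq2$ and all local groups have odd order, then $c$ can be taken in any non-zero class of $\Lambda/2\Lambda$.
\end{proposition}

\begin{proof}
The space $M$ is a manifold if every local group acts faithfully on the fibre of $c$. It is then K-contact if $c$ lies in the open cone of symplectic classes \cite[Section 7.1]{BG}. It is simply connected if $c$ is primitive, by the exact sequence $\pi_2^{\orb}(\cX)\stackrel{c}{\to}\ZZ\to\pi_1(M)\to1$.

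Let $t_i\in\Lambda$ be the class of the reduced preimage of $D_i$ in the charts. Its character is the normal one at points of $D_i$, and is trivial elsewhere. Each singular point lies on one surface, and weights at crossings are coprime. So $c_0=\sum t_i$ is faithful everywhere. If $b_2(X)=1$, take for $c$ the positive generator of $\Lambda$. It is faithful because $c_0$ is a multiple of it.

Otherwise, let $r$ be the least common multiple of the orders of the local groups. Every $c\equiv c_0 \pmod r$ is faithful, and is divisible by no prime factor of $r$. If $r$ is odd, we may also prescribe a non-zero class modulo $2$, and replace $r$ by $2r$. Choose a basis of $\Lambda$ whose first vector is in the symplectic cone. Fix all coordinates of $c$ but the first, with the required residues and the second one non-zero. Take the first coordinate large, with the required residue, and congruent to $1$ modulo the primes which divide the second coordinate but not $r$. Then $c$ is primitive and symplectic.
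\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:exist}]
In each orbifold, choose $\Sigma$ and $e$ as in the table. The last column comes from \eqref{eqn:genus}.
\[
\begin{array}{c|c|c|c}
X&\Sigma&e&2g(D)-2\\ \hline
X_0&T_0&19d&171d^2+9d\\
X_1&L&d&d^2+(6g-3)d\\
X_k,\ k\geq2&T_2&2d&2d^2\\
X_9'&L&d&d^2+3d
\end{array}
\]
Let $m=\prod_{d\in\cD}p_d$. Give $\Sigma$ the weight $m$ (or $p_0m$ for $X_0$), and the other surfaces the weights $m^2,m^3,\dots$. Then $\pi_1^{\orb}=1$ by Proposition \ref{prop:pi1}. For each $d\in\cD$ in turn, apply Lemma \ref{lem:split} with $p=p_d$. At the end $\Sigma$ has weight $1$ (or $p_0$ for $X_0$). Proposition \ref{prop:seifert} gives manifolds with the stated homology. Over the manifold $X_9'$ the structure is semi-regular.
\end{proof}

\section{Non-existence of algebraic surfaces with the given curves}\label{sec:5}

\subsection{Frames}

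Suppose that $M$ is a Sasakian Smale--Barden manifold with $b_2=k$ and homology as in Theorem \ref{thm:non}. Then $M$ is a Seifert bundle over a projective surface $Y$ with cyclic quotient singularities \cite{BG,Ruk}, with $b_2(Y)=k+1$. The isotropy curves are locally coordinate axes. So they are smooth, at most two pass through any point, and two that meet have coprime multiplicities. The smooth part $Y^\circ$ is the orbit space of $M$ minus finitely many circles, hence $\pi_1(Y^\circ)=1$.

Fix $d\in\cD$. The isotropy curves with multiplicity divisible by $p_d$ are disjoint. They are linearly independent, by the surjectivity in Theorem \ref{thm:homology}. By \eqref{eqn:H2} there are exactly $k+1$ of them, and their genera are half the exponents in the $p_d$-part of $H_2(M,\ZZ)$. We call them the \emph{frame} of $d$. Different values of $d$ give different frames, as the genera differ.

A frame is an orthogonal basis of $H_2(Y,\QQ)$. By the Hodge index theorem, one of its members $D$ has positive square and the rest have negative square. Moreover, the irreducible curves orthogonal to $D$ are linearly independent, so they are exactly the other members. Thus $D$ determines its frame. The frame is \emph{good} if $D\subset Y^\circ$.

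Let $S$ be the minimal resolution of $Y$, and $K=K_S$. The surface $S$ is simply connected and $H^2(S,\QQ)$ is spanned by curves. So $p_g=q=0$, $\operatorname{Pic}(S)=H^2(S,\ZZ)$ and $K^2=10-b_2(S)$. For disjoint smooth curves $E_i\subset S$, restriction gives an isomorphism
\begin{equation}\label{eqn:adj}
H^0\big(S,K+\textstyle\sum E_i\big)\cong\bigoplus H^0(E_i,K_{E_i}).
\end{equation}

For a good frame, write $D=mH$ with $m\geq1$ and $H\in\operatorname{Pic}(S)$ primitive. The class $H$ is nef. Put $n=H^2$ and $\kappa=K\cdot H$, so that
\begin{equation}\label{eqn:nk}
2g(D)-2=m(mn+\kappa).
\end{equation}
Let $E_1,\dots,E_k\subset S$ be the proper transforms of the other members. If $k\geq1$, then $K+E_1$ is effective by \eqref{eqn:adj}. Hence $\kappa\geq0$ and $g(D)\geq2$ in that case.

A bound on the number of singular points is also the first step in \cite{Kollar,Mu2}. We use the orbifold Bogomolov--Miyaoka--Yau inequality \cite{Mi,KM}: if a projective surface $Y'$ has quotient singularities of orders $n_x$, and $K_{Y'}$ or $-K_{Y'}$ is nef, then
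\begin{equation}\label{eqn:BMY}
\textstyle\sum_x(1-1/n_x)\leq\chi(Y').
\end{equation}

\begin{lemma}\label{lem:sing}
The surface $Y$ has at most $4k+6$ singular points. Hence at most $8k+12$ frames are not good.
\end{lemma}

\begin{proof}
Run the minimal model program $Y\to Y'$, with $j$ contractions. All the surfaces involved have quotient singularities. On the minimal resolution, each contracted curve is a $(-1)$-curve. Blowing it down gives a resolution of the next surface, whose exceptional divisor has normal crossings. So the curve passes through at most two singular points, and $Y$ has at most $2j$ more singular points than $Y'$.

If $\pm K_{Y'}$ is nef, then $Y'$ has at most $2\chi(Y')=2(k+3-j)$ singular points by \eqref{eqn:BMY}. Otherwise $j=k-1$, and there is a fibration $Y'\to\PP^1$ with irreducible rational fibres. On the minimal resolution, a fibre through a singular point contains a unique $(-1)$-curve. This curve has multiplicity $\geq2$ and meets at most two other components. So the fibre of $Y'$ is multiple and contains at most two singular points.

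At most two multiple fibres are unaffected by $Y\to Y'$. Indeed, three of them would make a non-trivial triangle group a quotient of $\pi_1(Y^\circ)$. So $Y$ has at most $2j+2(j+2)=4k$ singular points in this case.
\end{proof}

We will recover $(n,\kappa)$ from a single genus as follows.

\begin{lemma}\label{lem:arith}
Let $n,n_0\geq1$ and $\kappa,\kappa_0$ be integers of absolute value at most $B$. Let $d\geq3B^2$ be a prime, and suppose that $m(mn+\kappa)=d(dn_0+\kappa_0)$ for an integer $m\geq1$. Then for some integer $a\geq1$, either
\begin{enumerate}
\item[(i)] $n_0=a^2n$ and $\kappa_0=a\kappa$; or
\item[(ii)] $a^2=nn_0$, $a\kappa=-n\kappa_0$, and $a$ divides $dn_0+\kappa_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Either $m=ad$ or $mn+\kappa=ad$, with $a\geq1$. In the second case $ma=dn_0+\kappa_0$. The two cases give respectively
\[
d(a^2n-n_0)=\kappa_0-a\kappa,\qquad d(a^2-nn_0)=n\kappa_0+a\kappa .
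\]
Each left side is at least $d(a^2-B^2)$, and each right side has absolute value at most $B^2+aB$. This forces $a<2B$. Then the right side is smaller than $d$ in absolute value, so both sides vanish.
\end{proof}

\subsection{The case $k=0$}

\begin{proof}[Proof of Theorem \ref{thm:non}(a)]
Let $N\subset H^2(S,\ZZ)$ be the lattice spanned by the exceptional curves. Since $H_1(Y^\circ,\ZZ)=0$, the map $H^2(S,\ZZ)\to N^*$ is onto. So $N$ is primitive, and the divisor class group $H^2(S,\ZZ)/N$ of $Y$ is infinite cyclic. It maps onto $N^*/N=\bigoplus\ZZ/n_x$, hence the orders $n_x$ of the singular points are pairwise coprime.

The class $H$ generates $N^\perp$, so it is the same for all good frames. By unimodularity $n=\prod n_x$. The ample generator $A$ of the class group satisfies
\[
H=nA,\qquad A^2=1/n,\qquad K_Y\sim\kappa A .
\]
As $\frac12+\frac23+\frac45+\frac67+\frac{10}{11}>3$, inequality \eqref{eqn:BMY} allows at most four singular points. So at most eight frames are not good.

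In particular, two frames with $d\leq10$ are good. They give $m_1<m_2$ with
\[
0<m_i(m_in+\kappa)\leq B=17190 .
\]
Then $\kappa\leq B$, $n<m_2n+\kappa\leq B$, and $-\kappa<m_1n<m_2(m_2n+\kappa)\leq B$.

There is also a good frame with $d>10^9>3B^2$ prime. Apply Lemma \ref{lem:arith} to it, with $(n_0,\kappa_0)=(171,9)$. In case (ii), the prime $19$ would divide $a$, and so $9(19d+1)$, which is false. Therefore
\[
(n,\kappa)=(19,3)\quad\text{or}\quad(171,9).
\]

The prime $p_0$ provides an isotropy curve $C\sim jA$ of genus $1$, with $j\geq1$. The orbifold adjunction formula for $C$ reads
\[
j(j+\kappa)=n\sum_{x\in C}(1-1/n_x).
\]
If $n=19$, the right side is $0$ or $18$, so $j=3$. If $n=171=9\cdot19$, the right side is one of $0,152,162,170,314$. Only $162$ has the form $j(j+9)$ with $j\geq1$, so $j=9$.

In both cases $C\sim K_Y$. Thus $Y^\circ$ carries a non-zero holomorphic $2$-form. It extends to $S$, because quotient singularities are rational. This contradicts $p_g=0$.
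\end{proof}

\subsection{The case $k=1$}

\begin{lemma}\label{lem:castelnuovo}
Let $H$ be a divisor with $H^2=1$ on a smooth projective surface $S$. Let $d_1,\dots,d_4$ be pairwise coprime positive integers, with product $l$. Suppose that there are curves $D_i\in|d_iH|$, no three of which have a common point. Then $K\cdot H<l^3$.
\end{lemma}

\begin{proof}
The equations of any three of the curves define a morphism from $S$ to the weighted projective plane $\PP(d_h,d_i,d_j)$, of degree $d_hd_id_j$. The system $|lH|$ is free. The field generated by the ratios of its sections contains the function fields of these four planes. So the degree of the map given by $|lH|$ divides the four products $d_hd_id_j$, and hence equals $1$.

A general member of $|lH|$ is therefore a smooth irreducible curve, birational to a projective curve of degree $l^2$. Its genus is at most that of a smooth plane curve of this degree. By adjunction, $l^2+l\,K\cdot H\leq l^2(l^2-3)$.
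\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}(b)]
Put $\kappa_0=6g-3$. We first check that the hypothesis can be met. For large $x$, consider the pairs of primes $(d,q)$ with
\[
d\leq x,\qquad x^{12}\leq q\leq2x^{12},\qquad d\equiv1,\ q\equiv2\pmod3 .
\]
By the prime number theorem for progressions, their number is of order $x^{13}/\log^2x$. The values $2q-d$ are $\equiv3\pmod6$ and lie in $[x^{12},4x^{12}]$. So some value $\kappa_0$ is taken at least $35$ times.

Now consider the $35$ frames. Since $b_2(Y)=2$, there are at most two curves of negative square on $Y$. So in all but two frames, the negative member is the one of genus $g$. By Lemma \ref{lem:sing}, at least $13$ of these frames are good. Seven of them share their negative member, and hence their class $H$. For these seven,
\[
m(mn+\kappa)=d(d+\kappa_0)=2dq ,
\]
where $q=(d+\kappa_0)/2>2d$ is prime. As $\kappa\geq0$, we have $m<q$, so $m\in\{1,2,d,2d\}$.

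Each of $m=1$ and $m=2$ occurs for at most one $d$. So does $m=2d$, since it means $4dn+2\kappa=d+\kappa_0$. Hence $m=d$, that is $dn+\kappa=d+\kappa_0$, for four primes $d_1,\dots,d_4$. This gives $n=1$ and $\kappa=\kappa_0$. Lemma \ref{lem:castelnuovo} now yields $\kappa_0<(d_1d_2d_3d_4)^3\leq\kappa_0$, a contradiction.
\end{proof}

\subsection{The case $k\geq2$}

Here every frame has $k$ members of genus $1$. In a good frame these are the negative ones, since $g(D)\geq2$.

\begin{lemma}\label{lem:bounded}
There is a constant $B$, depending only on $k$, such that $n,\kappa\leq B$ for all good frames.
\end{lemma}

\begin{proof}
All bounds below depend only on $k$. By Lemma \ref{lem:sing}, some frame with $d\leq8k+13$ is good. Its positive member $D$ has bounded genus $G$, and $D^2\geq1$, $0\leq K\cdot D\leq2G-2$.

The divisor $K+D$ is effective by \eqref{eqn:adj}. A curve on which it is negative would be a $(-1)$-curve disjoint from $D$. But the curves disjoint from $D$ are the $E_i$ and the exceptional curves of $S\to Y$. So $K+D$ is nef, and
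\[
0\leq(K+D)^2=K^2+4G-4-D^2 .
\]
This bounds $b_2(S)=10-K^2$. For an exceptional curve of square $-b$, the Hodge index theorem gives
\[
(b-2)^2/b\leq(K\cdot D)^2/D^2-K^2,
\]
so $b$ is bounded. For a smooth elliptic curve $E\subset S$, the divisor $K+E$ is effective. So the logarithmic inequality $(K+E)^2\leq3\chi(S-E)$ of \cite{Mi} applies. It reads $K^2-E^2\leq3\chi(S)$, which bounds $-E^2$.

Now take any good frame. Let $N$ be the negative definite lattice spanned by its $E_i$ and the exceptional curves. There are finitely many possibilities for the Gram matrix of these curves and for their degrees against $K$. So $\det N$ is bounded, and so is the square of the projection $K_N$ of $K$ to $N\otimes\QQ$. Since $H$ generates $N^\perp$ in a unimodular lattice, $n\leq|\det N|$. Finally, $\kappa^2/n=K^2-K_N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}(c)]
We may assume $B\geq3$, and we take $3B^2$ as the constant in the statement. By Lemma \ref{lem:sing}, there is a good frame with $d\geq3B^2$ prime. Put $E=E_1+\dots+E_k$. Then $h^0(K+E)=k$ by \eqref{eqn:adj}, and $(K+E)\cdot H=\kappa$. Only finitely many curves are orthogonal to $H$, so every moving curve has positive degree against $H$.

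For $\sA_k$ and $\sA_k\oplus(\ZZ/2)^2$, apply Lemma \ref{lem:arith} with $(n_0,\kappa_0)=(2,0)$. Both alternatives give $\kappa=0$. So $|K+E|$ has no moving part, which contradicts $k\geq2$.

For $\sA_9'$, take $(n_0,\kappa_0)=(1,3)$. As $\kappa\geq0$, we get $n=1$ and $\kappa=3$. By \eqref{eqn:adj}, a general member of $|K+E|$ is disjoint from $E$. Blow up $S$ away from $E$ to resolve the base points, keeping the notation. Then $K+E\sim\Gamma+F$, where $F$ is effective, $|\Gamma|$ is free of dimension $8$, $\Gamma\cdot E=0$ and $\Gamma\cdot H\leq3$.

If the image in $\PP^8$ were a curve, it would have degree at least $8$, and then $\Gamma\cdot H\geq8$. So the image is a surface, and we may take $\Gamma$ smooth and irreducible. The Hodge index theorem gives $\Gamma^2\leq9$. Also
\[
2g(\Gamma)-2=\Gamma^2+(\Gamma+F-E)\cdot\Gamma\geq2\Gamma^2 .
\]
Hence Clifford's theorem applies to $\cO_\Gamma(\Gamma)$, and gives
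\[
8\leq h^0(\cO_\Gamma(\Gamma))\leq\tfrac12\Gamma^2+1\leq\tfrac{11}2 ,
\]
a contradiction.
\end{proof}

\section{The second Stiefel--Whitney class}\label{sec:6}

It remains to prove the claims about spin structures in Theorem \ref{thm:exist}. We keep the notation of Proposition \ref{prop:seifert}. The bundle $TM$ is the sum of a trivial line and the pull-back of $T\cX$. The Gysin sequence gives $H^2(M,\ZZ)=\Lambda/\ZZ c$. Therefore $M$ is spin if and only if
\begin{equation}\label{eqn:spin}
c_1(\cX)=c_1(X)-\sum(m_i-1)t_i\ \in\ 2\Lambda+\ZZ c .
\end{equation}
All the weights chosen in Section \ref{sec:4} are odd, so for them $c_1(\cX)\equiv c_1(X)$ modulo $2\Lambda$.

\begin{proof}[End of the proof of Theorem \ref{thm:exist}]
For $k=0$ we have $\Lambda=\ZZ c$, so $M$ is spin.

For $k=1$, all local groups have odd order. So every element of $\Lambda$ pairs with $L$ to a fraction with odd denominator. As $c_1(X_1)\cdot L=3-6g$ is odd, $c_1(\cX)\notin2\Lambda$. By Proposition \ref{prop:seifert}, we can take $c$ congruent to $c_1(\cX)$ modulo $2\Lambda$, or to another non-zero class. Then $M$ is spin or non-spin, respectively.

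Let $k\geq2$. Since $c_1(Z)=0$, the blow-up in Section \ref{subsec:Xk} has first Chern class $-\sum(B_j+2B'_j)$. Its restriction to $X_k^\circ$ is divisible by $2$. As $H^2_{\orb}(X_k,\ZZ)=H^2(X_k^\circ,\ZZ)$, the class $c_1(X_k)$ is divisible by $2$, and $M$ is spin.

Finally, double the weight of $T_1$. Proposition \ref{prop:pi1} and Lemma \ref{lem:split} still apply, and the new manifold has homology $\sA_k\oplus(\ZZ/2)^2$. Now $c_1(\cX)\equiv t_1$ modulo $2\Lambda$. Suppose that $t_1\equiv jc$ for an integer $j$. At a general point of $T_1$, the local group has even order and $t_1$ is faithful, so $j$ is odd. At the singular point on $T_2$, the local group has even order, $t_1$ is trivial and $c$ is faithful, so $j$ is even. Thus \eqref{eqn:spin} fails, and the manifold is not spin.
\end{proof}

\end{document}
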